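\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[left=2cm,right=2cm,top=2.5cm,bottom=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{s}[theorem]{}
\newtheorem{example}[theorem]{Example}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fy}{\mathfrak{y}}
\DeclareMathOperator{\Ass}{Ass}

\begin{document}
\title{The stable Harbourne conjecture in regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be a radical ideal of big height $h\geq 2$ in a regular ring. We prove that $I^{(hr-h+1)}\subseteq I^r$ for all large $r$, which is the stable Harbourne conjecture, and that the resurgence of $I$ is strictly smaller than $h$. Both statements hold in every characteristic, including mixed characteristic, and extend to ideals that are not radical. The proof compares symbolic and ordinary powers along one curve for each exceptional divisor of the normalized blow-up of $I$. For radical ideals in rings containing a field, we give an explicit bound, in terms of multiplicities, for the point from which the containment holds.
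\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to prove the stable Harbourne conjecture. We show that the linear containment between symbolic and ordinary powers in a regular ring can always be improved by a linear amount, apart from the trivial case of big height one.

Let $I$ be a radical ideal in a regular ring $R$, and let $h$ be its big height, the largest height of a minimal prime of $I$. I. Swanson \cite{Swa} showed that $I^{(cr)}\subseteq I^r$ for some $c$ and all $r$. By the work of L. Ein, R. Lazarsfeld and K. Smith \cite{ELS}, M. Hochster and C. Huneke \cite{HH02}, L. Ma and K. Schwede \cite{MS}, and T. Murayama \cite{Mur1,Mur2}, one has
\begin{equation}\label{uniform}
I^{(hr)}\subseteq I^r\qquad\text{for all } r\geq 1.
\end{equation}
C. Bocci and B. Harbourne \cite{BH} introduced the \emph{resurgence}
$$\rho(I)=\sup\{k/r \mid I^{(k)}\not\subseteq I^r\}.$$
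It is at most $h$ by \eqref{uniform}, and they showed that it can be arbitrarily close to $h$.

Harbourne conjectured that $I^{(hr-h+1)}\subseteq I^r$ for all $r$, see \cite{Primer}. M. Dumnicki, T. Szemberg and H. Tutaj-Gasi\'nska \cite{DST} found a counterexample with $h=r=2$. E. Grifo \cite{Gri} then formulated the \emph{stable Harbourne conjecture}: the containment holds for all $r\gg0$. She also asked whether, when $h\geq2$, the number $h-1$ can be replaced by an arbitrary constant. Both statements follow if $\rho(I)<h$, a property called \emph{expected resurgence} by Grifo, Huneke and V. Mukundan \cite{GHM1}. Whether $\rho(I)=h\geq 2$ can occur is studied in \cite{HKZ}.

The conjecture is known for several classes of ideals. These include ideals defining $F$-pure rings \cite{GH}, space monomial curves and ideals defining Gorenstein rings under additional hypotheses \cite{Gri,GHM1,GHM2}, and sufficiently large general sets of points \cite{BGHN}. M. DiPasquale, C. Francisco, J. Mermin and J. Schweig \cite{DFMS} expressed the asymptotic resurgence through the Rees valuations of $I$. DiPasquale and B. Drabkin \cite{DD} reduced expected resurgence to the corresponding inequality for that invariant. To our knowledge, the general case has remained open, even for homogeneous ideals in a polynomial ring.

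Our main result is Theorem \ref{main}. For $I$ as above with $h\geq2$, it gives a number $\delta>0$ such that
$$I^{(k)}\subseteq\overline{I^r}\qquad\text{whenever}\qquad k\geq(h-\delta)r.$$
Consequently $\rho(I)<h$, and for every constant $C$ we have $I^{(hr-C)}\subseteq I^r$ for all $r\gg0$, see Corollaries \ref{stable} and \ref{resurgence}. No assumption on the characteristic or on excellence is needed. The theorem also covers non-radical ideals, and containments in the powers of a fixed symbolic power $I^{(m)}$.

Our argument has some resemblance to one of S. Das, S. Dubey, S. Roy and J. K. Verma \cite[Section 6]{DDRV}. To compare the saturated and ordinary powers of an ideal in a two-dimensional graded domain, they pass to the blow-up, which is a curve, and adjoin a variable to the ring. The growth of the saturated powers is then governed by a slope that can be read off on the curve. We work in any dimension, one exceptional divisor at a time. Such a divisor defines a valuation $v$, and hence the germ of a curve. After adjoining variables, this curve becomes a regular curve $y_1=\cdots=y_n=0$ with parameter $t$. We then compare the slope $v(I^{(k)})/k$ with $\alpha=v(I)$.

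The new point is that an ideal of height at least two contains a form $u$ in $y_1,\ldots,y_n$ alone, say of degree $N$, with a unit coefficient. Its use is easiest to see in characteristic $p$. Let $f\in I^{(k)}$, let $Q$ be a power of $p$, and suppose that $k+s\geq hQ$. Then
$$fu^s\in I^{[Q]}\subseteq (t^{\alpha Q},y_1^Q,\ldots,y_n^Q).$$
If $sN<Q$, the initial form of $fu^s$ along the curve is not affected by the $y_i^Q$, and therefore $v(f)\geq\alpha Q$. So $k$ need only be about $(h-1/N)Q$ instead of $hQ$. The Frobenius containment used here is that of \cite{HH02}, and the small perturbation by $u$ resembles tie-breaking in birational geometry. In mixed characteristic we replace Frobenius by roots in a big Cohen--Macaulay algebra, in the manner of \cite{Mur2}.

Section \ref{prelim} states the results that we quote. Section \ref{curve} contains the computation along a regular curve, and Section \ref{valuation} turns it into an inequality for every discrete valuation. In Section \ref{contain} we deduce the containments, an effective version, and an inequality between the $\varepsilon$-multiplicity and the $j$-multiplicity. We end with some examples.

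\section{Notations and preliminaries}\label{prelim}

\begin{s}\emph{Symbolic powers}.
Let $I$ be a proper ideal in a regular ring $R$. The symbolic power $I^{(k)}$ is the intersection of the contractions of the ideals $I^kR_P$ for $P\in\Ass(R/I)$. We write $\ell(-)$ for the analytic spread and set
$$h(I)=\max\{\ell(IR_P)\mid P\in\Ass(R/I)\}.$$
If $I$ is radical, then $h(I)$ is its big height. The containment \eqref{uniform} holds for every ideal $I$ and every positive integer $h\geq h(I)$, see \cite{Mur1}. We use this fact only in Corollary \ref{resurgence}.
\end{s}

\begin{s}\emph{Rees valuations}.
Let $J$ be a nonzero proper ideal in a Noetherian domain $R$. There are finitely many discrete valuations $v$ of the fraction field, nonnegative on $R$ and positive on $J$, such that for all $r\geq1$
\begin{equation}\label{rees}
\overline{J^r}=\{f\in R\mid v(f)\geq r\,v(J)\text{ for each such }v\}.
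\end{equation}
These are the Rees valuations of $J$, see \cite[Chapter 10]{HS}. They come from the exceptional divisors of the normalized blow-up of $J$. We normalize all discrete valuations to have value group $\mathbb Z$.

If $R$ is regular and $J$ has $\mu$ generators, the Brian\c con--Skoda theorem \cite[Chapter 13]{HS} gives
\begin{equation}\label{BS}
\overline{J^{r+\mu-1}}\subseteq J^r\qquad\text{for all }r\geq1.
\end{equation}
If $\dim R=d<\infty$, then \eqref{BS} also holds with $\mu=d$.
\end{s}

\begin{s}\emph{Four quoted theorems}.
The first theorem adjoins the variables. The next two are needed only in mixed characteristic, and the last only in equal characteristic zero. We write $S^+$ for the absolute integral closure of a domain $S$.
\end{s}

\begin{theorem}[{\cite[Theorem 1.1]{AFH}}]\label{cohen}
A local homomorphism $R\to V$ of Noetherian local rings, with $V$ complete, factors as $R\to A\to V$. Here $A$ is a complete Noetherian local ring, $R\to A$ is flat and local with regular closed fibre, and $A\to V$ is surjective.
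\end{theorem}

\begin{theorem}[{\cite[Theorem 4.2]{Hei}}]\label{heitmann}
Let $S$ be a complete Noetherian local domain of mixed characteristic $(0,p)$. Let $\fb$ be an ideal generated by $h$ elements, let $m\geq1$, and let $x\in\overline{\fb^{m+h-1}}$. Then there is a nonzero $\gamma\in S$ such that $\gamma^{1/i}x\in(\fb^m,p^i)S^+$ for all $i\geq1$.
\end{theorem}

\begin{theorem}[{\cite{And}, \cite[6.7]{HH92}}]\label{andre}
A complete regular local ring $A$ of mixed characteristic has an $A^+$-algebra $B$ that is a balanced big Cohen--Macaulay $A$-module. Such a $B$ is faithfully flat over $A$.
\end{theorem}

\begin{theorem}[{\cite[Section 4]{AS}}]\label{lefschetz}
Let $K$ be a field of characteristic zero and $X$ a finite set of variables. There are fields $K_j$ of positive characteristic, an ultrafilter $\mathcal U$ on the index set, and a faithfully flat homomorphism from $K[[X]]$ to the ultraproduct $\prod_{\mathcal U}K_j[[X]]$ that sends each variable to itself.
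\end{theorem}

\begin{s}\textbf{Notations}.
All regular rings are Noetherian. We write $\lambda(-)$ for length and $e(-)$ for the Hilbert--Samuel multiplicity. In characteristic $p$, the ideal $\fa^{[Q]}$ is the Frobenius power of $\fa$. For a valuation $v$ we put $v(J)=\min\{v(f)\mid f\in J\}$ and $\widehat v(I)=\inf_k v(I^{(k)})/k$.
\end{s}

\section{Initial forms along a regular curve}\label{curve}

\begin{s}\textbf{Setup}.\label{setA}
Let $(A,\fn)$ be a complete regular local ring with regular system of parameters $t,y_1,\ldots,y_n$, where $n\geq1$. Put $\fy=(y_1,\ldots,y_n)$ and $V=A/\fy$. Then $V$ is a discrete valuation ring with uniformizer $t$, and $\mathrm{gr}_{\fy}A=V[Y_1,\ldots,Y_n]$.

For $0\neq g\in A$, let $o(g)$ be the $\fy$-adic order of $g$. Let $\tau(g)$ be the largest integer $a$ such that $t^a$ divides the initial form of $g$ in $V[Y_1,\ldots,Y_n]$. Both $o$ and $\tau$ are additive on products, since $t$ is a prime element of this domain. For every $a\geq0$,
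\begin{equation}\label{tau}
\tau(g)\geq a\iff g\in(t^a)+\fy^{o(g)+1}.
\end{equation}
Indeed, if $g-t^ax\in\fy^{o(g)+1}$, then $g$ and $t^ax$ have the same initial form. The converse follows by lifting the initial form.
\end{s}

\begin{lemma}[With hypotheses as in Setup \ref{setA}]\label{form}
Let $\fc\subseteq\fn$ be an ideal of height at least two. Then there is a nonzero $u\in\fc$ with $o(u)\geq1$ and $\tau(u)=0$.
\end{lemma}

\begin{proof}
Put $\bar A=A/\fc$. The fibre cone $\bigoplus_{j\geq0}\fy^j\bar A/\fn\fy^j\bar A$ is a quotient of $(A/\fn)[Y_1,\ldots,Y_n]$. Its dimension is at most $\dim\bar A\leq n-1$. So some nonzero form, of degree $N\geq1$, maps to zero in it.

Lift this form to a form $F\in A[Y_1,\ldots,Y_n]$. Then $F(y)\in\fc+\fn\fy^N$. After changing the coefficients of $F$ by elements of $\fn$, we have $F(y)\in\fc$. Since $F$ has a unit coefficient, $u=F(y)$ satisfies $o(u)=N$ and $\tau(u)=0$.
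\end{proof}

\begin{lemma}[With hypotheses as in Setup \ref{setA}]\label{root}
Let $B$ be a faithfully flat $A$-algebra, and let $\alpha,Q\geq1$. Suppose that $\zeta\in(t^\alpha,\fy)B$ satisfies $\zeta^Q=G$, where $0\neq G\in A$ and $o(G)<Q$. Then $\tau(G)\geq\alpha Q$.
\end{lemma}

\begin{proof}
Write $\zeta=\xi+\eta$ with $\xi\in t^\alpha B$ and $\eta\in\fy B$. Put $b=o(G)$ and $C=Q(b+1)$. Take an integer $l>b+1$ and put $L=lQ$.

For $0\leq i\leq L$, the element $\zeta^{L-i}\eta^i$ lies in $\fy^aB$, where
$$a=b\left\lfloor\frac{L-i}{Q}\right\rfloor+i\;\geq\; lb-b+i\left(1-\frac bQ\right)\;\geq\; lb-b+\frac iQ .$$
Hence $\zeta^{L-i}\eta^i\in\fy^{lb+1}B$ when $i\geq C$.

Now expand $G^l=\sum_{j=0}^L\binom Lj\xi^{L-j}\eta^j$. For $j\geq C$, the term $\xi^{L-j}\eta^j=(\zeta-\eta)^{L-j}\eta^j$ is a combination of elements $\zeta^{L-i}\eta^i$ with $i\geq C$, so it lies in $\fy^{lb+1}B$. For $j<C$, the term is a multiple of $t^{\alpha(L-C)}$. By faithful flatness,
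$$G^l\in(t^{\alpha(L-C)})+\fy^{lb+1}\qquad\text{in }A.$$
Since $o(G^l)=lb$, \eqref{tau} gives $l\,\tau(G)\geq\alpha(lQ-C)$. Divide by $l$ and let $l\to\infty$.
\end{proof}

The following proposition is the main step.

\begin{proposition}[With hypotheses as in Setup \ref{setA}]\label{key}
Let $\alpha,h,m,q$ be positive integers, let $0\leq b<q$, and put $c=m+h-1$. Let $\fa$ and $\fb$ be ideals such that $\fb$ is generated by $h$ elements and
$$\fb^m\subseteq\fa\subseteq(t^\alpha)+\fy.$$
Let $w\in A$ be a nonzerodivisor on $A/\fa$. If $g\in\fy^b$ and $wg\in\fb^{cq}$, then $g\in(t^{\alpha q})+\fy^{b+1}$.
\end{proposition}

\begin{proof}
We may assume that $g\notin\fy^{b+1}$, so that $o(g)=b$. By \eqref{tau}, we must show that $\tau(g)\geq\alpha q$.

\smallskip
\emph{Case 1: $A$ has characteristic $p>0$.} Let $Q$ be a power of $p$. If nonnegative integers $a_1,\ldots,a_h$ have sum $cQ$, then $\sum\lfloor a_i/Q\rfloor>c-h=m-1$. Therefore $\fb^{cQ}\subseteq(\fb^m)^{[Q]}\subseteq\fa^{[Q]}$.

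Put $l=\lceil Q/q\rceil$. Then $w^lg^l\in\fa^{[Q]}$. Frobenius is flat on $A$, so $w^Q$, and hence $w$, is a nonzerodivisor on $A/\fa^{[Q]}$. Thus
$$g^l\in\fa^{[Q]}\subseteq(t^{\alpha Q})+\fy^Q.$$
Since $b<q$, we have $o(g^l)=lb<Q$ for large $Q$. Then \eqref{tau} gives $l\,\tau(g)\geq\alpha Q$. As $Q/l\to q$, the assertion follows.

\smallskip
\emph{Case 2: $A$ has mixed characteristic $(0,p)$.} Choose $z\in A^+$ with $z^q=g$. The ring $S=A[z]$ is a complete local domain with $S^+=A^+$. Since $(wz)^q\in(\fb^c)^q$, the element $wz$ is integral over $\fb^cS$. By Theorem \ref{heitmann}, there is a nonzero $\gamma\in S$ such that
$$w\,\gamma^{1/i}z\in(\fa,p^i)A^+\qquad\text{for all }i\geq1.$$
Replacing $\gamma$ by a nonzero multiple, we may assume that $\gamma\in A$.

Apply the Artin--Rees lemma to the ideal $(p)$ and the submodule $w(A/\fa)$ of $A/\fa$. Since $w$ is a nonzerodivisor on $A/\fa$, we obtain an integer $i_0$ with
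$$(\fa,p^i):_Aw\subseteq(\fa,p^{i-i_0})\qquad\text{for all }i\geq i_0.$$
The ideal $(t^\alpha)+\fy$ is $\fn$-primary, so it contains $(\fa,p^{i-i_0})$ for large $i$.

Let $B$ be as in Theorem \ref{andre}. Colon ideals commute with flat extension. So for large $i$ the image $\zeta$ of $\gamma^{1/i}z$ in $B$ lies in $(t^\alpha,\fy)B$. We have $\zeta^{iq}=\gamma^qg^i$, and $o(\gamma^qg^i)=q\,o(\gamma)+ib<iq$ for large $i$. Lemma \ref{root} gives
$$q\,\tau(\gamma)+i\,\tau(g)\geq\alpha iq.$$
Divide by $i$ and let $i\to\infty$.

\smallskip
\emph{Case 3: $A$ contains $\mathbb Q$.} Write $A=K[[t,y]]$. Let $A\to\Pi=\prod_{\mathcal U}A_j$ be given by Theorem \ref{lefschetz}, where $A_j=K_j[[t,y]]$. Represent the images of $g$, of $w$ and of fixed generators of $\fa$ and $\fb$ by families of elements of the $A_j$. This defines elements $g_j,w_j$ and ideals $\fa_j,\fb_j$ of $A_j$.

The hypotheses $\fb^m\subseteq\fa\subseteq(t^\alpha)+\fy$, $g\in\fy^b$ and $wg\in\fb^{cq}$ are witnessed by finitely many equations in $A$. So they hold in $A_j$ for almost all $j$. By flatness, $w$ is a nonzerodivisor on $\Pi/\fa\Pi=\prod_{\mathcal U}A_j/\fa_j$. Hence $w_j$ is a nonzerodivisor on $A_j/\fa_j$ for almost all $j$.

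Case 1 now gives $g_j\in(t^{\alpha q})+\fy^{b+1}A_j$ for almost all $j$. This ideal has a finite generating set independent of $j$, so $g\in(t^{\alpha q},\fy^{b+1})\Pi$. We conclude by faithful flatness.
\end{proof}

\section{Symbolic powers along a discrete valuation}\label{valuation}

\begin{s}\textbf{Setup}.\label{setR}
Let $R$ be a regular domain and $I$ a proper ideal of height at least two. Let $\Sigma$ be a finite nonempty set of primes of $R$, and put
$$W=R\setminus\bigcup_{P\in\Sigma}P,\qquad I_k=I^kR_W\cap R.$$
Then $I\subseteq I_1$ and $I_jI_k\subseteq I_{j+k}$, and the elements of $W$ are nonzerodivisors on $R/I_k$. For $\Sigma=\Ass(R/I)$ we have $I_k=I^{(k)}$. Fix an integer $h\geq2$ with $\ell(IR_P)\leq h$ for all $P\in\Sigma$ containing $I$.

Let $v$ be a discrete valuation of the fraction field of $R$, nonnegative on $R$, with $v(I)>0$. Let $\fp$ be its centre on $R$. When $I$ is radical, put
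$$e_v(I)=\sum_P e(R_\fp/PR_\fp),$$
where $P$ runs over the minimal primes of $I$ contained in $\fp$.

Replace $R$ by $R[T]$, extend $I$ and the primes of $\Sigma$, and replace $v$ by its Gauss extension. This changes none of the numbers $v(I_k)$, $v(I)$, $\ell(IR_P)$ and $e_v(I)$. So in the proofs we assume that the residue fields of $v$ and of the primes in $\Sigma$ are infinite.
\end{s}

\begin{lemma}[With hypotheses as in Setup \ref{setR}]\label{reduction}
There are an ideal $\fb\subseteq I$ generated by $h$ elements and an integer $k_0\geq0$ with the following property. For each $k\geq1$, some $w\in W$ satisfies $wI_{k+k_0}\subseteq\fb^k$.
\end{lemma}

\begin{proof}
The ring $R_W$ is semilocal, and its maximal ideals come from the maximal members $P_1,\ldots,P_l$ of $\Sigma$. For each $j$, choose $b_{j1},\ldots,b_{jh}\in I$ generating a reduction of $IR_{P_j}$. If $I\not\subseteq P_j$, this means that they generate the unit ideal.

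By the Chinese remainder theorem, there are $b_1,\ldots,b_h\in IR_W$ with $b_i\equiv b_{ji}$ modulo $P_jIR_W$ for all $i$ and $j$. By Nakayama's lemma, they generate a reduction of $IR_{P_j}$ for every $j$, and hence a reduction of $IR_W$. Clear denominators, and let $\fb$ be the ideal they generate in $R$. Then $I^{k+k_0}R_W\subseteq\fb^kR_W$ for some $k_0$ and all $k$. The lemma follows because $I_{k+k_0}$ is finitely generated.
\end{proof}

\begin{theorem}[With hypotheses as in Setup \ref{setR}]\label{slope}
The following statements hold.
\begin{enumerate}[$(a)$]
\item There is an integer $N\geq1$ such that, for all $k,m\geq1$,
$$\frac{v(I_k)}{k}\;\geq\;\frac{v(I_m)}{m+h-1-1/N}.$$
\item If $R$ contains a field and $I$ is radical, one can take $N=e_v(I)\,v(I)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $V$ be the completion of the valuation ring of $v$. Factor $R_\fp\to V$ as $R_\fp\to A\to V$ by Theorem \ref{cohen}. Then $A$ is a complete regular local ring, flat over $R$. The kernel $\fy$ of $A\to V$ is generated by part of a regular system of parameters. By going down, $IA$ has height at least two. So we are in Setup \ref{setA}, and every nonzero $f\in R$ satisfies $o(f)=0$ and $\tau(f)=v(f)$.

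\smallskip
$(a)$ By Lemma \ref{form}, there is $u\in IA$ with $\tau(u)=0$ and $N:=o(u)\geq1$. We show that this $N$ works for any such $u$.

Fix $k$ and $m$, and put $c=m+h-1$ and $\alpha=v(I_m)$. We may assume that $\alpha\geq1$. Let $\fb$ and $k_0$ be as in Lemma \ref{reduction}. With $\fa=I_mA$, we have
$$\fb^mA\subseteq\fa\subseteq(t^\alpha)+\fy.$$
Choose $f\in I_k$ with $v(f)=v(I_k)$. For $s\geq1$ put
$$q=sN+1,\qquad j=\left\lceil\frac{cq+k_0-s}{k}\right\rceil,\qquad g=f^ju^s .$$
Then $g\in I_{kj+s}A\subseteq I_{cq+k_0}A$. So $wg\in\fb^{cq}A$ for some $w\in W$. By flatness, $w$ is a nonzerodivisor on $A/\fa$. Moreover $o(g)=sN<q$ and $\tau(g)=j\,v(f)$.

Proposition \ref{key}, with $b=sN$, and \eqref{tau} give $j\,v(f)\geq\alpha q$. As $s\to\infty$, the ratio $q/j$ tends to $k/(c-1/N)$. This proves $(a)$.

\smallskip
$(b)$ The inequality in $(a)$ becomes weaker as $N$ grows. So it suffices to find $u$ as above with $o(u)\leq e_v(I)v(I)$. Write $A=K[[t,y]]$, where $K$ is an infinite coefficient field.

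Let $P\subseteq\fp$ be a minimal prime of $I$. Put $\bar A=A/PA$ and $\kappa=\dim\bar A\leq n-1$. The map $R_\fp\to A$ is flat, with Cohen--Macaulay fibres since $A$ is regular. Hence every associated prime of $\bar A$ has dimension $\kappa$. Since the closed fibre is regular, $e(\bar A)=e(R_\fp/PR_\fp)$.

Put $a=v(P)\leq v(I)$. Then $PA+\fy=(t^a)+\fy$, so $\fy\bar A$ contains $t^a$ and is primary to the maximal ideal. We claim that
\begin{equation}\label{mult}
e(\fy\bar A)\leq a\,e(\bar A).
\end{equation}
This is clear if $\kappa=0$. Otherwise, choose $K$-linear forms $z_1,\ldots,z_\kappa$ in $t,y$ that generate a reduction of $\fn\bar A$. By taking linear combinations, we may assume that $z_1,\ldots,z_{\kappa-1}\in\fy$. Then $z_1,\ldots,z_{\kappa-1},z_\kappa^a$ is a system of parameters contained in $\fy\bar A$, of multiplicity $a\,e(\bar A)$. This proves \eqref{mult}.

After a $K$-linear change of the $y_i$, the elements $y_1,\ldots,y_\kappa$ generate a reduction of $\fy\bar A$. Then $\bar A$ is a finite torsion-free module of rank $e(\fy\bar A)$ over the normal domain $D=K[[y_1,\ldots,y_\kappa]]$. The characteristic polynomial $\chi$ of multiplication by $y_n$ has coefficients in $D$, and $u_P=\chi(y_n)$ lies in $PA$. Since $n>\kappa$ and $\chi$ is monic, $u_P$ is a nonzero element of $K[[y_1,\ldots,y_n]]$ of order at most $e(\fy\bar A)$. In particular $\tau(u_P)=0$, and $o(u_P)\geq1$ because $u_P$ is not a unit.

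The product $u=\prod_Pu_P$ lies in $IA$. It satisfies $\tau(u)=0$ and, by \eqref{mult}, $o(u)\leq e_v(I)v(I)$.
\end{proof}

\section{Containments and resurgence}\label{contain}

\begin{s}\textbf{Setup}.\label{setI}
Let $R$ be a regular ring, $I$ a proper ideal of $R$, and $h$ an integer with $h\geq\max\{2,h(I)\}$.
\end{s}

We can now prove the main result.

\begin{theorem}[With hypotheses as in Setup \ref{setI}]\label{main}
For every $m\geq1$ there is a rational number $0<\delta\leq1$ such that, for all positive integers $k$ and $r$,
$$I^{(k)}\subseteq\overline{\big(I^{(m)}\big)^r}\qquad\text{whenever}\qquad k\geq(m+h-1-\delta)\,r.$$
\end{theorem}

\begin{proof}
A regular ring is a finite product of regular domains. So we may assume that $R$ is a domain and that $I$ is nonzero and proper. Since $R$ is locally factorial, $I=\fd J$, where $\fd$ is an invertible ideal and $J$ is either $R$ or an ideal of height at least two.

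Put $\Sigma=\Ass(R/I)$, define $W$ as in Setup \ref{setR}, and put $J_k=J^kR_W\cap R$. The associated primes of $\fd^k$ have height one and contain $I$, so they belong to $\Sigma$. Hence $\fd^kR_W\cap R=\fd^k$. It follows that $I^{(k)}\subseteq\fd^k$ and $\fd^{-k}I^{(k)}\subseteq J_k$. The reverse inclusion is clear, so
$$I^{(k)}=\fd^kJ_k\qquad\text{for all }k\geq1.$$

We claim that there is $0<\delta\leq1$ such that $J_k\subseteq\overline{(J_m)^r}$ whenever $k\geq(m+h-1-\delta)r$. This is trivial if $J_m=R$. Otherwise, let $v$ be a Rees valuation of $J_m$. Since $J^m\subseteq J_m$, we have $v(J)>0$. For $P\in\Sigma$ containing $J$, the ideals $IR_P$ and $JR_P$ differ by a principal factor and have the same analytic spread. So Theorem \ref{slope}$(a)$ applies to $J$ and $v$, and provides an integer $N_v$.

Let $\delta$ be the least of the finitely many numbers $1/N_v$. If $k\geq(m+h-1-\delta)r$, then $v(J_k)\geq r\,v(J_m)$ for every Rees valuation $v$ of $J_m$. The claim follows from \eqref{rees}.

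Finally, $h\geq2$ and $\delta\leq1$ imply that such a $k$ is at least $mr$. Therefore
$$I^{(k)}=\fd^kJ_k\subseteq\fd^{mr}\,\overline{(J_m)^r}\subseteq\overline{\big(I^{(m)}\big)^r}.\qedhere$$
\end{proof}

\begin{corollary}[With hypotheses as in Setup \ref{setI}]\label{stable}
For all integers $m\geq1$ and $C\geq0$,
$$I^{(r(m+h-1)-C)}\subseteq\big(I^{(m)}\big)^{r+C}\qquad\text{for all }r\gg0.$$
In particular, the stable Harbourne conjecture holds for every radical ideal in every regular ring.
\end{corollary}

\begin{proof}
Suppose that $I^{(m)}$ has $\mu$ generators. For large $r$ we have
$$r(m+h-1)-C\geq(m+h-1-\delta)(r+C+\mu-1).$$
Apply Theorem \ref{main} and \eqref{BS}. For a radical ideal of big height $h\geq2$, take $m=1$ and $C=h-1$. A radical ideal of big height at most one is locally principal and its symbolic and ordinary powers agree, so the conjecture holds for it as well.
\end{proof}

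The passage to the resurgence is the argument of \cite{GHM1,DD}.

\begin{corollary}[With hypotheses as in Setup \ref{setI}]\label{resurgence}
We have $\rho(I)<h$.
\end{corollary}

\begin{proof}
Take $\delta$ for $m=1$, and suppose that $I$ has $\mu$ generators. Assume that $I^{(k)}\not\subseteq I^r$. By Theorem \ref{main} and \eqref{BS}, $k<(h-\delta)(r+\mu-1)$. So there is an $r_1$, depending only on $I$ and $h$, such that $k/r\leq h-\delta/2$ if $r\geq r_1$. If $r<r_1$, then $k\leq hr-1$ by \eqref{uniform}, and so $k/r\leq h-1/r_1$.
\end{proof}

\begin{corollary}\label{effective}
Let $R$ be a regular domain of finite dimension $d$ containing a field. Let $I$ be a proper radical ideal of height at least two and big height $h$. Then the following statements hold.
\begin{enumerate}[$(a)$]
\item Let $N$ be the maximum of $e_v(I)v(I)$ over the Rees valuations $v$ of $I$. Then
$$I^{(hr-h+1)}\subseteq I^r\qquad\text{for all }r\geq hdN.$$
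\item Every valuation $v$ as in Setup \ref{setR} satisfies
$$h\,\widehat v(I)-v(I)\geq\frac1{h\,e_v(I)}.$$
\end{enumerate}
\end{corollary}

\begin{proof}
$(a)$ By Theorem \ref{slope}$(b)$ and \eqref{rees}, $I^{(k)}\subseteq\overline{I^r}$ whenever $k\geq(h-1/N)r$. If $r\geq hdN$, then $hr-h+1\geq(h-1/N)(r+d-1)$. Now use \eqref{BS} with $\mu=d$.

$(b)$ Put $N_v=e_v(I)v(I)$. Theorem \ref{slope} gives $(h-1/N_v)\,\widehat v(I)\geq v(I)$. Hence
$$h\,\widehat v(I)-v(I)\geq\frac{\widehat v(I)}{N_v}\geq\frac{v(I)}{hN_v}.\qedhere$$
\end{proof}

We next return to the invariants studied in \cite{DDRV}. In a local ring $(R,\fm)$ of dimension $d$, put
$$\varepsilon(I)=\limsup_{k\to\infty}\frac{\lambda\big(H^0_\fm(R/I^k)\big)}{k^d/d!},\qquad j(I)=\lim_{k\to\infty}\frac{\lambda\big(H^0_\fm(I^k/I^{k+1})\big)}{k^{d-1}/(d-1)!}.$$
One always has $\varepsilon(I)\leq j(I)$.

\begin{corollary}[With hypotheses as in Setup \ref{setI}]
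Assume further that $(R,\fm)$ is local of dimension $d$, that $\fm\notin\Ass(R/I)$, and that $j(I)>0$. Then $\varepsilon(I)<(1-h^{-d})\,j(I)$.
\end{corollary}

\begin{proof}
Take $\delta$ for $m=1$, let $I$ have $\mu$ generators, and put $r_k=\lfloor k/(h-\delta)\rfloor-\mu$. The ideal $\fm$ contains a nonzerodivisor on $R/I$. So $I^k:\fm^\infty\subseteq I^{(k)}\subseteq I^{r_k}$ for large $k$. Therefore
$$\lambda\big(H^0_\fm(R/I^k)\big)\leq\lambda\big(H^0_\fm(I^{r_k}/I^k)\big)\leq\sum_{i=r_k}^{k-1}\lambda\big(H^0_\fm(I^i/I^{i+1})\big).$$
This gives $\varepsilon(I)\leq\big(1-(h-\delta)^{-d}\big)j(I)$.
\end{proof}

\begin{s}\textbf{Some examples}.
The following examples show the limits of these statements.
\end{s}

\begin{example}
The Fermat ideal $I=\big(x(y^3-z^3),\,y(z^3-x^3),\,z(x^3-y^3)\big)$ in $\mathbb C[x,y,z]$ has $h=2$ and $I^{(3)}\not\subseteq I^2$, see \cite{DST}. So Corollary \ref{stable} cannot hold for all $r$. The star configurations of \cite{BH} have resurgence arbitrarily close to $h$. So the number $\delta$ in Theorem \ref{main} must depend on $I$.
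\end{example}

\begin{example}
Let $R=\mathbb C[x,y,z]_{(x,y,z)}$, with maximal ideal $\fm$, and let $v$ be the $\fm$-adic order. Fix $s\geq4$ and distinct complex numbers $a_1,\ldots,a_s$. Put
$$P_i=(z-a_iy,\;x-a_i^{s-1}y^{s-2}),\qquad I=P_1\cap\cdots\cap P_s.$$
Thus $I$ defines $s$ smooth curves, $h=2$ and $e_v(I)=s$.

For each $j$, let $p_j$ be the polynomial of degree at most $s-2$ with $p_j(a_i)=a_i^{s-1}$ for all $i\neq j$. The element $F_j=x-y^{s-2}p_j(z/y)$ has order one and lies in $P_i$ for $i\neq j$. Hence $F=F_1\cdots F_s\in I^{(s-1)}$, and $\widehat v(I)\leq s/(s-1)$.

We check that $v(I)=2$. The product $F_1F_2$ lies in $I$. The ideal $I$ is generated by polynomials that are homogeneous for the weights $(s-2,1,1)$. Up to a scalar, such a polynomial of order one is either a linear form in $y,z$, or $x-y^{s-2}p(z/y)$ with $\deg p\leq s-2$. The first cannot vanish on all the curves. Neither can the second, since $T^{s-1}-p(T)$ cannot have $s$ roots.

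Together with Corollary \ref{effective}$(b)$, this gives
$$\frac1{2s}\leq2\,\widehat v(I)-v(I)\leq\frac2{s-1}.$$
So the dependence on $e_v(I)$ in that corollary has the correct order.

Moreover, if $s-1$ divides $r$, then $F^{2r/(s-1)}$ is an element of $I^{(2r)}$ of order less than $3r$. Thus $I^{(2r)}\not\subseteq\fm^rI^r$ for infinitely many $r$. Harbourne and Huneke \cite{HaHu} conjectured the containment $I^{(hr)}\subseteq\fm^{(h-1)r}I^r$ for points in projective space. The example shows that it has no stable analogue for arbitrary radical ideals in regular local rings.
\end{example}

\end{document}
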